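\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\UW}{\operatorname{UW}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Ricci flows with Type I scalar curvature]{On the quantization of Ricci flows with Type I scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53E20, 53C25, 53C23}
\keywords{Ricci flow, gradient Ricci soliton, scalar curvature, Urysohn width.}

\begin{abstract}
The constant scalar curvature of a gradient shrinking Ricci soliton is an integer multiple of the soliton constant. We show that this quantization persists without self-similarity. To every closed $n$-dimensional Ricci flow with $R\leq A/(T-t)$ there corresponds an integer $k\neq 1$ such that the volume is $(T-t)^{k/2+o(1)}$. Moreover, the manifold maps to an $(n-k)$-dimensional complex with fibers of diameter $O(\sqrt{T-t})$, while its $(n-k-1)$-dimensional Urysohn width stays bounded away from zero. For $k>0$, some blow-up limit is the product of $\RR^{n-k}$ with a compact, possibly singular, shrinking soliton.
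\end{abstract}

\maketitle

\section{Introduction and main results}

A \emph{gradient shrinking Ricci soliton} is a complete Riemannian manifold $(M^n,g)$ with a function $f$ satisfying
\begin{equation}\label{soliton}
Rc+H_f=\lambda g,\qquad \lambda>0,
\end{equation}
where $Rc$ is the Ricci tensor and $H_f$ is the Hessian of $f$. It generates a self-similar solution of the Ricci flow $\partial_tg_t=-2Rc$ which ends at a finite time $T$. If the scalar curvature $R$ of the soliton is constant, then $2(T-t)R$ is constant in space and time along this flow. Fern\'andez-L\'opez and Garc\'{\i}a-R\'{\i}o \cite[Theorems 1 and 10]{FG} proved that the constant belongs to $\{0,2,3,\dots,n\}$. They identified it with the dimension of the focal variety of $f$. For the rigid solitons $N^k\times\RR^{n-k}$ of Petersen and Wylie \cite{PW}, it is the number $k$ of directions that shrink.

Most of the later work concerns Cao's conjecture that every shrinking soliton with constant scalar curvature is rigid (see \cite{CZ,Ho,HLOWZ} and their references). We do not settle that conjecture. We ask instead whether the integer $k$ is a feature of solitons or of the singularities which they model, and we show that it belongs to the singularities.

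Throughout, $(M^n,g_t)$, $t\in[0,T)$, is a Ricci flow on a closed connected manifold, with $n\geq2$ and $T<\infty$. It has \emph{Type I scalar curvature} if
\begin{equation}\label{typeI}
R\leq \frac{A}{T-t}
\end{equation}
for some $A>0$. Nothing is assumed about the rest of the curvature tensor. Condition \eqref{typeI} holds for all Type I flows and for all flows whose time slices have constant scalar curvature. It also holds at every finite-time singularity of the K\"ahler--Ricci flow on a compact manifold. This is due to Perelman in the anticanonical case \cite{ST} and to Jian and Song \cite{JS} in general.

Let $V(t)$ be the volume of $g_t$. Our first result quantizes its rate of decay.

\begin{theorem}\label{quant}
Let $(M^n,g_t)$ be a closed Ricci flow with Type I scalar curvature. Then there is an integer $k\in\{0,2,3,\dots,n\}$ such that, for every $\eps>0$ and all $t\in[0,T)$,
$$
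c\,(T-t)^{k/2}\leq V(t)\leq C_\eps\,(T-t)^{k/2-\eps},
$$
where $c$ and $C_\eps$ are positive constants.
\end{theorem}

Every value is attained, by $S^k\times T^{n-k}$ if $k\geq2$ and by a flat torus if $k=0$. In the K\"ahler case $V$ is a polynomial in $t$, for cohomological reasons, and Theorem \ref{quant} is obvious. No such formula is available for a general Ricci flow.

The integer $k$ again counts the directions that shrink. Recall that the \emph{Urysohn width} $\UW_j(M,g)$ is the infimum of the numbers $w$ for which some continuous map from $M$ to a $j$-dimensional simplicial complex has all its fibers of diameter at most $w$. Our main result says that the flow collapses in exactly $k$ directions, and that it does so at the parabolic rate.

\begin{theorem}\label{width}
Let $(M^n,g_t)$ and $k$ be as in Theorem \ref{quant}. Then
$$
\UW_{n-k}(M,g_t)\leq\Lambda\sqrt{T-t}\qquad\text{for all } t\in[0,T).
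$$
Here $\Lambda$ depends only on $n$, $A$ and lower bounds for $T\min R(\cdot,0)$ and for Perelman's entropy $\inf_{0<\tau\leq T}\mu(g_0,\tau)$. If $k<n$, then
$$
\inf_{t\in[0,T)}\UW_{n-k-1}(M,g_t)>0 .
$$
\end{theorem}

The products $N^k\times\RR^{n-k}$ reappear as singularity models. Convergence is meant in the sense of Bamler \cite{B2,B3}. In particular, a limit may be singular along a set of codimension at least four.

\begin{theorem}\label{model}
Let $(M^n,g_t)$ and $k$ be as in Theorem \ref{quant}, and suppose that $k>0$. Then there are points $(x_i,t_i)$ and scales $r_i\to0$, with $(T-t_i)/r_i^2\to0$, such that the flows $r_i^{-2}g_{t_i+r_i^2t}$ based at $x_i$ converge to a shrinking soliton $N^k\times\RR^{n-k}$ with $N$ compact.
\end{theorem}

Let $\overline R(t)$ denote the average of $R$ over $(M,g_t)$. In terms of scalar curvature we obtain the following counterpart of the theorem of \cite{FG}.

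\begin{corollary}\label{scalar}
If \eqref{typeI} holds, then
$$
\lim_{t\to T}\frac{2}{|\log(T-t)|}\int_0^t\overline R(s)\,ds=k .
$$
In particular, if $2(T-t)R$ converges uniformly to a constant, then that constant belongs to $\{0,2,3,\dots,n\}$. If every $g_t$ has constant scalar curvature, then \eqref{typeI} holds automatically.
\end{corollary}

Song \cite{So} characterized the K\"ahler--Ricci flows that shrink to a point, confirming a conjecture of Tian. For these flows Perelman's estimate \cite{ST} bounds the diameter by $C\sqrt{T-t}$. The extreme value $k=n$ gives a Riemannian version of this picture.

\begin{corollary}\label{extinct}
If \eqref{typeI} holds, then exactly one of the following occurs:
\begin{itemize}
\item[(i)] $\diam(M,g_t)\leq\Lambda\sqrt{T-t}$ and $c(T-t)^{n/2}\leq V(t)\leq C(T-t)^{n/2}$ for all $t$;
\item[(ii)] $\diam(M,g_t)\geq c$ and $V(t)\geq c(T-t)^{(n-1)/2}$ for all $t$.
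\end{itemize}
\end{corollary}

The topology of $M$ restricts the value of $k$. The following bound is attained by $S^k\times T^{n-k}$.

\begin{corollary}\label{topology}
If \eqref{typeI} holds and there are $j$ classes in $H^1(M;\RR)$ with non-zero cup product, then $k\leq n-j$.
\end{corollary}

Jian, Song and Tian \cite{JST} conjectured a Type I bound for the diameter of the fibers contracted by a K\"ahler--Ricci flow. Theorem \ref{width} gives a metric statement of this kind, which does not require a holomorphic contraction to exist.

\begin{corollary}\label{kahler}
Let $g_t$ be a K\"ahler--Ricci flow on a compact K\"ahler manifold which becomes singular at a finite time $T$. Let $\nu$ be the numerical dimension of the limiting class. Then $\UW_{2\nu}(M,g_t)\leq\Lambda\sqrt{T-t}$. If $\nu>0$, then $\UW_{2\nu-1}(M,g_t)$ is bounded away from zero.
\end{corollary}

\begin{remark}
Enders, M\"uller and Topping \cite{EMT} showed that the volume of the singular set of a Type I flow tends to zero, and Gianniotis \cite{Gi} estimated the rate. Bamler showed that blow-ups of closed flows are singular solitons, first under \eqref{typeI} \cite{B0} and then in general \cite{B3}. In \cite{B3} he also extended the quantitative stratification of Cheeger and Naber \cite{CN} to Ricci flows. Stratification bounds volumes only from above, and our upper bounds rest on it.

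What we add is a matching lower bound. Under \eqref{typeI}, a Euclidean factor which is visible at one time and one scale leaves a topological trace which survives until time $T$. The fact that the two bounds match is what produces an integer.
\end{remark}

\begin{remark}
We have not removed the $\eps$ from Theorem \ref{quant} when $0<k<n$. We do not expect the theorem to hold without \eqref{typeI}. In the degenerate neckpinches of \cite{AIK}, the collapsing cylindrical region has length of order $(T-t)^{1/j}$ with $j\geq3$. Its volume is therefore of order $(T-t)^{(n-1)/2+1/j}$.
\end{remark}

\section{Proof of the results}

The proof compares two dimensions. One is the largest dimension of a cube in $M$ whose opposite faces remain apart until time $T$. The other is the largest dimension of a Euclidean factor in a blow-up limit. The first bounds the volume from below and the second bounds it from above, and we show that they agree.

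We assume \eqref{typeI} and put $\rho=\rho(t)=\sqrt{T-t}$. The distance, the open balls and the volume measure of $g_t$ are denoted by $d_t$, $B_t(x,r)$ and $|\cdot|_t$. Constants may depend on the flow but not on $t$. The maximum principle gives $R\geq\min R(\cdot,0)$, so $V$ is bounded above. Perelman's no local collapsing theorem, in the form which needs only an upper bound on $R$ \cite[\S13]{KL}, gives $\kappa>0$ such that
\begin{equation}\label{noncollapse}
|B_t(x,r)|_t\geq\kappa r^n\qquad\text{for } 0<r\leq\rho(t).
\end{equation}

For $s<t$ let $K(x,t;y,s)$ be the heat kernel of the flow. Then $d\nu_{x,t;s}=K(x,t;\cdot,s)\,dg_s$ is a probability measure. Write $W^s$ for the $1$-Wasserstein distance of $g_s$ and $\mathcal N_{x,t}(\tau)$ for the pointed Nash entropy. The latter is non-increasing in $\tau$. By Perelman's monotonicity formula,
$$
-Y\leq\mathcal N_{x,t}(\tau)\leq0\qquad(0<\tau\leq t),\qquad\text{where}\quad -Y=\inf_{0<\tau\leq T}\mu(g_0,\tau)>-\infty.
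$$
We use three facts about $K$, valid for $0\leq s<t<T$.
\begin{itemize}
\item[(K1)] $W^s(\nu_{x,t;s},\nu_{y,t;s})\leq d_t(x,y)$ \cite[Lemma 2.7]{B1}.
\item[(K2)] There is a point $z$, an $H_n$-center of $(x,t)$, such that $W^s(\delta_z,\nu_{x,t;s})\leq\sqrt{H_n(t-s)}$ and
$$
K(x,t;y,s)\leq\frac{C_0e^{Y}}{(t-s)^{n/2}}\exp\Big(-\frac{d_s^2(z,y)}{9(t-s)}\Big)\qquad\text{for all } y\in M.
$$
Here $H_n$ depends only on $n$, and $C_0$ depends only on $n$ and a lower bound for $T\min R(\cdot,0)$ \cite[Proposition 3.12 and Theorem 7.2]{B1}.
\item[(K3)] $K(x,t;y,s)\geq(4\pi(t-s))^{-n/2}e^{-\ell(y,s)}$, where $\ell$ is the reduced distance from $(x,t)$ \cite[Corollary 9.5]{Pe}.
\end{itemize}

It is known that an upper bound on $R$ keeps the heat kernel concentrated near worldlines (compare \cite{BZ,JST}). We need this in the following form, which is uniform up to the singular time. It defines the constant $\Lambda$ of Theorem \ref{width}.

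\begin{lemma}\label{distance}
There is $\Lambda>0$, depending only on $n,A,Y,C_0$, such that
$$
d_t(x,y)\geq d_s(x,y)-\Lambda\rho(s)\qquad\text{for all } x,y\in M \text{ and } 0\leq s<t<T.
$$
\end{lemma}

\begin{proof}
By \eqref{typeI} we have $R(x,t-\tau)\leq A/\tau$. Testing the reduced distance from $(x,t)$ with the constant curve gives
$$
\ell(x,s)\leq\frac1{2\sqrt{t-s}}\int_0^{t-s}\sqrt\tau\,R(x,t-\tau)\,d\tau\leq A .
$$
Comparing (K3) with (K2) at $y=x$, we get $d_s(z,x)\leq C_1\sqrt{t-s}$ with $C_1=C_1(n,A,Y,C_0)$. Hence
$$
W^s(\delta_x,\nu_{x,t;s})\leq(C_1+\sqrt{H_n})\,\rho(s),
$$
and the same holds for $y$. Since $d_s(x,y)=W^s(\delta_x,\delta_y)$, the triangle inequality and (K1) give the claim with $\Lambda=2(C_1+\sqrt{H_n})$.
\end{proof}

A \emph{$j$-cube} in a metric space is a continuous map $\sigma$ from $[0,1]^j$ to that space. Let $F_a^0$ and $F_a^1$, for $a=1,\dots,j$, be the pairs of opposite faces of $[0,1]^j$. The \emph{size} of $\sigma$ is
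$$
\size(\sigma)=\min_{1\leq a\leq j}\ \operatorname{dist}\big(\sigma(F_a^0),\sigma(F_a^1)\big),
$$
and $0$-cubes have infinite size. We call a cube in $M$ \emph{persistent} if its size with respect to $d_s$ exceeds $\Lambda\rho(s)$ for at least one $s\in[0,T)$.

The next lemma is the classical argument of Besicovitch and Lebesgue (see \cite[\S7]{Gr}), applied at the scale $\rho$.

\begin{lemma}\label{lower}
Suppose that $M$ contains a persistent $j$-cube with $j\geq1$. Then $j\leq n$, and there is $b>0$ such that, for all $t\in[0,T)$,
$$
\diam(M,g_t)\geq b,\qquad \UW_{j-1}(M,g_t)\geq b,\qquad V(t)\geq\kappa\,(b/2)^j\rho(t)^{n-j}.
$$
\end{lemma}

\begin{proof}
Let $\sigma$ be the cube and let $s$ be as in the definition. By Lemma \ref{distance}, the size of $\sigma$ is bounded below by a positive constant on $[s,T)$. The metrics $g_t$ with $t\leq s$ are uniformly equivalent. So the size is at least some $b>0$ at all times, and this also bounds the diameter from below.

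By Lebesgue's covering theorem, every continuous map from $[0,1]^j$ to a $(j-1)$-dimensional complex has a fiber which meets two opposite faces. Composing maps defined on $M$ with $\sigma$ gives $\UW_{j-1}(M,g_t)\geq b$.

Fix $t$ and define $u:M\to\RR^j$ by $u_a=d_t(\cdot,\sigma(F_a^0))$. Each $u_a$ is $1$-Lipschitz, vanishes on $\sigma(F_a^0)$ and is at least $b$ on $\sigma(F_a^1)$. By the Poincar\'e--Miranda theorem, $u(M)\supset[0,b]^j$. Since $u$ is Lipschitz, it follows that $j\leq n$.

Choose a preimage of each point of $(2\rho\mathbb Z)^j\cap[0,b]^j$. This gives at least $(b/2\rho)^j$ points at mutual distance at least $2\rho$. The balls of radius $\rho$ about them are disjoint, so \eqref{noncollapse} gives the volume bound.
\end{proof}

From now on, $m\in\{0,\dots,n\}$ is the largest dimension of a persistent cube. We have
\begin{equation}\label{vollow}
V(t)\geq c\,\rho(t)^{n-m},
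\end{equation}
by Lemma \ref{lower} if $m\geq1$ and by \eqref{noncollapse} if $m=0$. We will prove the theorems with $k=n-m$.

We now recall the part of Bamler's theory that we need. In \cite[Definitions 5.1, 5.5 and 5.6]{B3} he defines what it means for a point $(x,t)$ to be \emph{$(\eps,r)$-selfsimilar}, \emph{$(\eps,r)$-static} and \emph{weakly $(j,\eps,r)$-split}. These are integral conditions with respect to $\nu_{x,t;s}$ for $s\in[t-\eps^{-1}r^2,\,t-\eps r^2]$, and they require $\eps^{-1}r^2\leq t$. They say, respectively, that up to an error $\eps$ the soliton equation holds, the Ricci tensor vanishes, and there are $j$ solutions of the heat equation with orthonormal gradients. We use these notions only through the results quoted below.

Put $r_0=\sqrt{T/8}$. For $t\geq T/2$ and $r\leq r_0$ set
$$
B_t^*(x,r)=\big\{y\in M:\ W^{t-r^2}(\nu_{x,t;t-r^2},\nu_{y,t;t-r^2})<r\big\}.
$$
This is the time-$t$ slice of Bamler's $P^*$-parabolic ball. It contains $B_t(x,r)$ by (K1).

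\begin{theorem}[Bamler]\label{strata}
Let $t\geq T/2$, $0<r\leq r_0$ and $x\in M$.
\begin{itemize}
\item[(i)] $|B_t^*(x,r)|_t\leq Cr^n$.
\item[(ii)] Let $j\geq0$ and $0<\delta<\eps<1$. Suppose that for no $y\in M$ and no $r'\in(\delta r,\eps r)$ the point $(y,t)$ is $(\eps,r')$-selfsimilar and, in addition, either $(\eps,r')$-static or weakly $(j+1,\eps,r')$-split. Then
$$
|B_t^*(x,r)|_t\leq C(n,Y,\eps)\,\delta^{\,n-j-\eps}r^n .
$$
\end{itemize}
\end{theorem}

Part (i) is a case of \cite[Theorem 9.8]{B1}. Under the hypothesis of (ii), the whole time slice lies in the effective stratum $\widetilde{\mathcal S}^{\eps,j}_{\delta r,\eps r}$ of \cite[Definition 11.1]{B3}. By \cite[Proposition 11.2]{B3}, the part of this stratum in a $P^*$-ball of radius $r$ is covered by $C(n,Y,\eps)\delta^{-j-\eps}$ $P^*$-balls of radius $\delta r$. By \cite[Theorem 9.8]{B1} again, each of these has time slices of volume at most $C(\delta r)^n$.

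We call $(x_i,t_i,r_i)$ a \emph{blow-up sequence} if there are $\eps_i\to0$ such that $(x_i,t_i)$ is $(\eps_i,r_i)$-selfsimilar and $\rho(t_i)\leq\eps_ir_i$. Then $r_i\to0$ and $t_i\to T$. The sequence is \emph{$j$-split} if the points are also weakly $(j,\eps_i,r_i)$-split. It is \emph{static} if they are also $(\eps_i,r_i)$-static.

Blow-up sequences always exist. Indeed, by \cite[Proposition 7.1]{B3}, for each $\eps$ there is $\eta>0$ such that $(x,t)$ is $(\eps,r)$-selfsimilar whenever $\eta^{-1}r^2\leq t$ and $\mathcal N_{x,t}(\eta r^2)-\mathcal N_{x,t}(\eta^{-1}r^2)\leq\eta$. Since $\mathcal N_{x,t}$ is monotone with values in $[-Y,0]$, this happens for some $r\geq\rho(t)/\eps$ once $t$ is close enough to $T$.

\begin{theorem}[Bamler]\label{limits}
Along a subsequence of any blow-up sequence, the flows $r_i^{-2}g_{t_i+r_i^2t}$ based at $x_i$ converge to a metric soliton. For almost every $\theta<0$, its time slice $(X,d_X)$ at time $\theta$ has the following properties.
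\begin{itemize}
\item[(i)] $X$ is the metric completion of its regular part $\Reg$. This is a connected smooth Riemannian $n$-manifold which satisfies \eqref{soliton} with $\lambda=1/(2|\theta|)$. The set $X\setminus\Reg$ has codimension at least four.
\item[(ii)] For every compact $Q\subset\Reg$ and all large $i$, there are continuous maps $\psi_i:Q\to M$ such that, with $s_i=t_i+\theta r_i^2$,
$$
r_i^{-1}d_{s_i}(\psi_i(p),\psi_i(q))\longrightarrow d_X(p,q)\qquad\text{uniformly on } Q\times Q.
$$
\item[(iii)] If the sequence is $j$-split, then the soliton splits off $\RR^j$. In particular $\Reg$ is a Riemannian product $\Reg'\times\RR^j$.
\item[(iv)] If the sequence is static, then $\Reg$ is a Riemannian cone, possibly with its vertex removed.
\end{itemize}
\end{theorem}

For the convergence and for (i), (iii) and (iv), see \cite[\S2, Proposition 12.1 and \S15]{B3}. For (ii), see \cite[Lemma 6.7 and Theorem 9.31]{B2}, together with the fact that the convergence is smooth on the whole regular part \cite[\S2.1]{B3}.

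The next lemma links the two dimensions.

\begin{lemma}\label{link}
\begin{itemize}
\item[(i)] If there is a $j$-split blow-up sequence, then $m\geq j$.
\item[(ii)] If there is a static or an $(n-1)$-split blow-up sequence, then $m=n$.
\item[(iii)] If $m<n$, then the limit of an $m$-split blow-up sequence is $N\times\RR^m$ with $N$ compact.
\end{itemize}
\end{lemma}

\begin{proof}
Pass to a limit, fix $\theta$ as in Theorem \ref{limits} and put $D=\Lambda\sqrt{|\theta|}$. Note that
$$
\frac{\rho(s_i)^2}{r_i^2}=|\theta|+\frac{\rho(t_i)^2}{r_i^2}\longrightarrow|\theta| .
$$
By Theorem \ref{limits}(ii), if $\sigma$ is a cube in $\Reg$ of size greater than $D$, then $\psi_i\circ\sigma$ is persistent for large $i$. Hence
\begin{equation}\label{key}
\text{every cube in $\Reg$ of size greater than $D$ has dimension at most $m$.}
\end{equation}

(i) For $p\in\Reg'$, the cube $\{p\}\times[0,2D]^j$ has size $2D$. Now apply \eqref{key}.

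(ii) A small coordinate cube in $\Reg$ is an $n$-cube of positive size. If the sequence is static, the dilations of the cone turn it into $n$-cubes of arbitrarily large size, so $m=n$.

If the sequence is $(n-1)$-split, then $\Reg'$ is a connected one-dimensional manifold and $\Reg$ is flat. By \eqref{soliton}, $f$ is strictly convex along geodesics, so $\Reg'$ is not a circle. It is therefore an open interval. A finite endpoint would put a copy of $\RR^{n-1}$ in $X\setminus\Reg$, contrary to Theorem \ref{limits}(i). Thus $\Reg=\RR^n$, and again $m=n$.

(iii) Write $\Reg=\Reg'\times\RR^m$ and let $N$ be the completion of $\Reg'$. Suppose that two points of $\Reg'$ are at distance greater than $D$, and join them by a path $\gamma$ in $\Reg'$. Then $\gamma\times[0,2D]^m$ is an $(m+1)$-cube of size greater than $D$, which contradicts \eqref{key}. So $\diam N\leq D$.

Now let $0<\eta<\sqrt{|\theta|}$, and let $p_1,\dots,p_l\in\Reg'$ have mutual distances greater than $2\eta$. For large $i$, the balls $B_{s_i}(\psi_i(p_a,0),\eta r_i)$ are disjoint and lie in a ball of radius $(D+2\eta)r_i$. By \eqref{noncollapse} and Theorem \ref{strata}(i) we get $l\kappa\eta^n\leq C(D+2\eta)^n$. Hence $N$ is totally bounded, and so it is compact.
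\end{proof}

\begin{lemma}\label{upper}
Let $j\geq0$, and suppose that no blow-up sequence is static or $(j+1)$-split. Then for every $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{local}
|B_t^*(x,r)|_t\leq C_\eps\Big(\frac r\rho\Big)^{j+\eps}\rho^n
\end{equation}
whenever $t\geq T/2$ and $\rho\leq r\leq r_0$. Moreover, $V(t)\leq C_\eps\,\rho^{\,n-j-\eps}$ for all $t\in[0,T)$.
\end{lemma}

\begin{proof}
It suffices to consider small $\eps$. For all sufficiently small $\eps$, there is no point $(y,t)$ which, for some $r'\geq\rho(t)/\eps$, is $(\eps,r')$-selfsimilar and either $(\eps,r')$-static or weakly $(j+1,\eps,r')$-split. Otherwise we could let $\eps\to0$ and obtain a blow-up sequence of one of the excluded types.

If $r\leq\eps^{-2}\rho$, then \eqref{local} follows from Theorem \ref{strata}(i). If $r>\eps^{-2}\rho$, put $\delta=\rho/(\eps r)<\eps$. Then Theorem \ref{strata}(ii) applies and gives
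$$
|B_t^*(x,r)|_t\leq C\,\delta^{-j-\eps}(\delta r)^n=C\Big(\frac{\eps r}{\rho}\Big)^{j+\eps}\Big(\frac\rho\eps\Big)^n,
$$
which proves \eqref{local}.

For the last assertion we may assume that $\rho(t)\leq r_0$. The metrics $g_s$ with $s\leq T-r_0^2$ are uniformly equivalent, and the space of probability measures on $M$ is compact in the Wasserstein distance. Hence any family of probability measures which is $r_0$-separated for $W^{t-r_0^2}$ has at most $l_0$ members, where $l_0$ does not depend on $t$. Take a maximal such family among the measures $\nu_{x,t;t-r_0^2}$, $x\in M$. Then $M$ is covered by at most $l_0$ sets $B_t^*(x,r_0)$, and we apply \eqref{local} with $r=r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
If $m=n$, then $V$ is bounded above and, by \eqref{vollow}, away from zero. So the theorem holds with $k=0$.

Suppose that $m<n$ and put $j=\min\{m,n-2\}$. By Lemma \ref{link}(i) and (ii), no blow-up sequence is static or $(j+1)$-split. Lemma \ref{upper} and \eqref{vollow} give
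$$
c\,\rho^{\,n-m}\leq V(t)\leq C_\eps\,\rho^{\,n-j-\eps}.
$$
Letting $t\to T$ shows that $m\leq j+\eps$ for every $\eps>0$. Hence $m=j\leq n-2$, and the theorem holds with $k=n-m\geq2$.
\end{proof}

To pass from volumes to widths we use a theorem of Liokumovich, Lishak, Nabutovsky and Rotman \cite{LLNR}, which proves a conjecture of Guth (see also \cite{Pa}). The $q$-dimensional \emph{Hausdorff content} of a set is the infimum of $\sum_a r_a^q$ over its covers by balls of radii $r_a$. The theorem states that for each integer $q\geq1$ there is $\eps_q>0$ with the following property. If every ball of radius $r$ in a compact metric space has $q$-dimensional Hausdorff content less than $\eps_qr^q$, then the $(q-1)$-dimensional Urysohn width of the space is at most $r$.

\begin{proof}[Proof of Theorem \ref{width}]
Since $n-k=m$, the lower bound is contained in Lemma \ref{lower}. The upper bound is trivial if $m=n$, so let $m<n$. The previous proof shows that \eqref{local} holds with $j=m$.

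Let $L\geq1$, and let $t$ be so close to $T$ that $(L+1)\rho\leq r_0$. Choose a maximal $2\rho$-separated subset of a ball of radius $L\rho$. The balls of radius $\rho$ about its points are disjoint and lie in the concentric ball of radius $(L+1)\rho$. By \eqref{noncollapse} and \eqref{local} with $\eps=\frac12$, the subset has at most $CL^{m+1/2}$ points, where $C$ is independent of $L$ and $t$. Thus the $(m+1)$-dimensional Hausdorff content of the ball is at most
$$
CL^{m+1/2}(2\rho)^{m+1}=2^{m+1}C\,L^{-1/2}\,(L\rho)^{m+1}.
$$
Fix $L$ so large that $2^{m+1}CL^{-1/2}<\eps_{m+1}$. Then $\UW_m(M,g_t)\leq L\rho(t)$ for all $t$ close to $T$.

It remains to replace $L$ by $\Lambda$. By Lemma \ref{distance}, for $s<t$ the $g_s$-diameter of any set exceeds its $g_t$-diameter by at most $\Lambda\rho(s)$. Therefore
$$
\UW_m(M,g_s)\leq\UW_m(M,g_t)+\Lambda\rho(s).
$$
Letting $t\to T$ gives $\UW_m(M,g_s)\leq\Lambda\rho(s)$ for every $s\in[0,T)$.
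\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Here $m<n$, so by Lemma \ref{link}(iii) it suffices to find an $m$-split blow-up sequence. If $m=0$, any blow-up sequence will do. Let $m\geq1$ and suppose that there is none. There is no static blow-up sequence either, by Lemma \ref{link}(ii). So Lemma \ref{upper} applies with $j=m-1$ and gives $V(t)\leq C\rho^{\,n-m+1/2}$. This contradicts \eqref{vollow}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scalar}]
Since $(\log V)'=-\overline R$, the limit formula is a restatement of $\log V(t)/\log(T-t)\to k/2$, which follows from Theorem \ref{quant}. If $2(T-t)R$ converges uniformly to a constant, then \eqref{typeI} holds, and the formula shows that the constant is $k$.

Finally, suppose that $R$ depends only on $t$. Then $R'=2|Rc|^2\geq\frac2nR^2$. If $R(s)>0$, then $R$ stays positive and $(1/R)'\leq-2/n$ on $[s,T)$. Hence $1/R(s)\geq\frac2n(T-s)$, and \eqref{typeI} holds with $A=n/2$.
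\end{proof}

\begin{proof}[Proof of Corollary \ref{extinct}]
If $m=0$, then no path in $M$ is a persistent $1$-cube, which means that $\diam(M,g_t)\leq\Lambda\rho(t)$ for all $t$. The volume bounds in (i) then follow from \eqref{vollow} and Theorem \ref{strata}(i). If $m\geq1$, then (ii) follows from Lemma \ref{lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{topology}]
We show that the product of any $m+1$ classes $\alpha_0,\dots,\alpha_m\in H^1(M;\RR)$ vanishes. By linearity we may assume that the classes are integral.

Following Ilmanen and Knopf \cite{IK}, represent $\alpha_a$ by closed $1$-forms $\omega_a(t)$ which are locally the differentials of solutions of the heat equation along the flow. By the Bochner formula, $\max|\omega_a(t)|_{g_t}$ is non-increasing. Hence, for $t$ close to $T$, each $\alpha_a$ vanishes on every loop of $g_t$-length less than $7\Lambda\rho$. Any loop in a ball of radius $3\Lambda\rho$ is homologous in $M$ to a sum of such loops. So each $\alpha_a$ restricts to zero on every ball of that radius.

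By Theorem \ref{width}, there is a map from $M$ to an $m$-dimensional complex whose fibers have diameter less than $2\Lambda\rho$. Take a sufficiently fine triangulation of the complex. Pull back the open stars of the vertices of its barycentric subdivision, and group them by the dimension of the corresponding simplex. This gives $M=U_0\cup\dots\cup U_m$, where each $U_a$ is a disjoint union of open sets of diameter less than $3\Lambda\rho$. Then $\alpha_a$ vanishes on $U_a$, so it comes from $H^1(M,U_a;\RR)$. The product therefore comes from $H^{m+1}(M,M;\RR)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kahler}]
Condition \eqref{typeI} holds by \cite{JS}. Let $d=n/2$ and let $\alpha$ be the limiting class, so that $[\omega_t]=\frac tT\,\alpha+\frac{T-t}{T}\,[\omega_0]$. The numbers $\int_M\alpha^p[\omega_0]^{d-p}$ are non-negative, and $\nu$ is the largest $p$ for which the number is positive. Expanding $\int_M[\omega_t]^d$ shows that $V(t)$ is comparable to $(T-t)^{d-\nu}$. Hence $k=2(d-\nu)$ and $n-k=2\nu$, and Theorem \ref{width} gives the result.
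\end{proof}

\end{document}
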